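# Beyond Corlette's gap: spectrum and ends of Spin(9) and quaternionic Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complete Spin(9) manifold of infinite volume has λ₁ > 100, improving Corlette's bound 96. We use this to strengthen Lam's one-end theorem to a 3-connectivity theorem. For quaternionic Kähler manifolds of dimension 4n and infinite volume, we raise the bound 8n to (n+2)² for n = 3, 4, 5, which is sharp, and to 14n−21 for n ≥ 6. This improves Corlette's gap theorem for F₄⁻²⁰ and for every Sp(n,1), n ≥ 2.

## 1. Introduction

Manifolds are connected, and λ₁ denotes the bottom of the L² spectrum of −Δ. A complete noncompact manifold with holonomy Spin(9) is a quotient of the Cayley hyperbolic plane [BG]. Quaternionic and Cayley hyperbolic spaces are normalized to have curvature in [−4,−1]. Quaternionic Kähler manifolds of dimension 4n ≥ 8 are normalized by Ric = −4(n+2). We write δ(Γ) for the critical exponent of a discrete group Γ.

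### Previous results

Lam [L] proved that a Spin(9) manifold with λ₁ ≥ 216/7 has only one end of infinite volume. Kong, Li and Zhou [KLZ] proved the quaternionic Kähler analogue. See [CI, CP] for related one-end theorems.

Corlette's gap theorem [C1, Theorem 4.4] rests on Kostant's classification of spherical unitary representations. For discrete groups of infinite covolume it gives

- λ₁ ≥ 96 and δ ≤ 16 in F₄⁻²⁰;
- λ₁ ≥ 8n and δ ≤ 4n in Sp(n,1).

In particular, Lam's hypothesis holds whenever the volume is infinite. The bound 8n extends to quaternionic Kähler manifolds by a linear Weitzenböck formula (see [SW] for the compact case). For convex cocompact groups, Olbrich [O] proved the strict inequalities δ < 16 and δ < 4n. I know of no better bounds; see [Sk] for a recent discussion of the gap.

On the topological side, Connell, Farb and McReynolds [CFM] proved vanishing of homology in degrees 13, 14 and 15 for infinite-volume Cayley hyperbolic manifolds without parabolics. Connell, McReynolds and Wang [CMW] bound the homological dimension in terms of δ, and the cohomological dimension under a growth hypothesis.

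### New results

**Theorem A.** There is an absolute constant ε₀ > 0 such that every complete Spin(9) manifold M of infinite volume has the following properties.

1. λ₁(M) ≥ 100 + ε₀.
2. There is a smooth positive F ∈ L²(M) such that, for every s > 0, the pair (M, {F < s}) is 3-connected.
3. If the injectivity radius is bounded below, then each set {F ≥ s} is compact, and M is homotopy equivalent to a CW complex of dimension at most 12.

The sets {F ≥ s} have finite volume and exhaust M. So the connectedness of {F < s} alone gives Lam's one-end theorem. Part 2 also gives π₁({F < s}) ≅ π₁(M) and π₂({F < s}) = 0. Cusps and infinitely generated groups are allowed.

**Theorem B.** Let M⁴ⁿ be a complete quaternionic Kähler manifold of infinite volume with Ric = −4(n+2). Then

$$\lambda_1(M)\ge \Lambda_n:=\begin{cases}(n+2)^2,&2\le n\le5,\\ 14n-21,&n\ge6.\end{cases}$$

For n ≤ 5 equality is attained. For n ≥ 6 the optimal constant is at most 16n−32.

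The case n = 2 of Theorem B is the known bound. For every n ≥ 3 we have Λₙ > 8n.

**Theorem C.** There is an absolute constant ε₁ > 0 such that every discrete subgroup Γ of infinite covolume satisfies

$$\delta(\Gamma)\le\begin{cases}11+\sqrt{21}-\varepsilon_1<15.583&\text{in }F_4^{-20},\\ 2n+1+\sqrt{3n^2-3}-\varepsilon_1&\text{in }Sp(n,1),\ 2\le n\le5,\\ 2n+1+\sqrt{4n^2-10n+22}=4n-\tfrac32+O(\tfrac1n)&\text{in }Sp(n,1),\ n\ge6.\end{cases}$$

Lattices of Spin(8,1) and Sp(n−1,1) have δ = 14 and δ = 4n−2 respectively. Thus, as n → ∞, Theorem C closes three quarters of the interval between the latter examples and Corlette's bound. I do not determine the optimal constants in Theorems A and C. The constants ε₀ and ε₁ come from compactness and are not explicit.

### Method

The numbers 96 and 8n are ends of complementary series, so unitarity alone cannot improve them. We use instead the *positivity* of an eigenfunction φ at the bottom of the spectrum, through a nonlinear Bochner formula for log φ. Integral Bochner identities for logarithms of positive solutions were used by Munteanu [M] for upper bounds on Kähler manifolds. Our topological argument adapts the Morse-theoretic idea of [CMW] to a Poincaré series.

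## 2. Linear preliminaries

We treat two cases together.

- **(Q)** M is quaternionic Kähler, d = 4 and n ≥ 2.
- **(O)** M is Cayley hyperbolic, d = 8 and n = 2.

Thus dim M = dn. Put

$$k=d-1,\qquad c=d(d-2)(n-1),\qquad \varepsilon=\frac1{n-1}.$$

We also allow M = Γ\X, where X is a quaternionic or Cayley hyperbolic space and Γ has torsion. In that case one computes on X and integrates over a fundamental domain.

In case (Q), let I₁, I₂, I₃ be a local quaternionic triple. In case (O), let I₁, …, I₉ be the local anticommuting symmetric involutions defining the Spin(9) structure. For a symmetric endomorphism S define

$$\widetilde S=S-\sum_{j=1}^3I_jSI_j\quad\text{(Q)},\qquad \widetilde S=\tfrac12\Big((\operatorname{tr}S)\,\mathrm{Id}+\sum_{j=1}^9\operatorname{tr}(I_jS)I_j\Big)\quad\text{(O)}.$$

The map $S\mapsto\widetilde S/d$ is a parallel, trace-preserving orthogonal projection.

For a unit vector e, the endomorphism $P_e=\widetilde{e\otimes e}$ is the orthogonal projection onto the d-dimensional quaternionic or Cayley line $L_e$ through e. In case (O), rotate the $I_j$ so that I₉e = e; then $P_e=(\mathrm{Id}+I_9)/2$. We have

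$$\operatorname{tr}\big(P_e\,R(\cdot,e)e\big)=-4k. \tag{1}$$

In case (Q) this is a classical identity; see [KLZ, §1]. In case (O) the Cayley lines have curvature −4.

**Lemma 1.** Put $t=\langle S,P_e\rangle$. Then $\widetilde Se=te+\zeta$ with $\zeta\perp L_e$, and

$$\langle S,\widetilde S\rangle\ge t^2+2|\zeta|^2+\varepsilon(\operatorname{tr}S-t)^2. \tag{2}$$

*Proof.* Write $\widetilde S$ in blocks with respect to $L_e\oplus L_e^\perp$. The first diagonal block is t·Id, and the block $L_e\to L_e^\perp$ multiplies all lengths by |ζ|. In case (Q) this holds because $\widetilde S$ is symmetric and commutes with the $I_j$. In case (O) it holds because a linear combination of I₁, …, I₈ is a multiple of an isometry exchanging $L_e$ and $L_e^\perp$.

The last block has size d(n−1) and trace d(tr S−t). Apply Cauchy–Schwarz to it and use $\langle S,\widetilde S\rangle=|\widetilde S|^2/d$. ∎

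**Lemma 2.** For a smooth function u, put m = ∇u and H = ∇²u. Then

$$\operatorname{div}\widetilde{m\otimes m}=(\Delta u)m+2Hm-\widetilde Hm, \tag{3}$$

$$\operatorname{div}\widetilde H=\nabla\Delta u+c\,m. \tag{4}$$

*Proof.* Write x⊙y = (x⊗y+y⊗x)/2. Polarizing $\widetilde{v\otimes v}\,v=|v|^2v$ gives

$$\widetilde{x\odot y}\,z+\widetilde{y\odot z}\,x+\widetilde{z\odot x}\,y=\langle x,y\rangle z+\langle y,z\rangle x+\langle z,x\rangle y.$$

Take x = eᵢ, y = Heᵢ, z = m, and sum over an orthonormal eigenbasis of H. Since $\operatorname{div}\widetilde{m\otimes m}=2\sum_i\widetilde{He_i\odot m}\,e_i$, we obtain (3).

For (4) in case (Q), the curvature identities in [KLZ, §1] give $\frac12\sum_iR(e_i,I_je_i)=4nI_j$. The Ricci identity then gives $\sum_i(\nabla_{e_i}H)I_je_i=4nI_jm$. Also div H = ∇Δu − 4(n+2)m. Hence

$$\operatorname{div}\widetilde H=\nabla\Delta u+(12n-4(n+2))m=\nabla\Delta u+8(n-1)m.$$

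In case (O), $\operatorname{div}\widetilde H-\nabla\Delta u$ is a Spin(9)-equivariant linear function of ∇H. It vanishes on every v⊗v⊗v, and hence on all totally symmetric tensors. By the Ricci identity it is an equivariant linear function of m, so it is a constant multiple of m.

To find the constant, take u to be a Busemann function. Then m = e is a unit vector, H = Id+Pₑ−2e⊗e, Δu = 22, and $\widetilde H=8\,\mathrm{Id}+6P_e$. By (3), div Pₑ = 8e. So the constant is 48 = c. ∎

Formula (4) is a version of the linear Bochner formulas in [C2, SW], and it recovers the known gap. For $u\in C_c^\infty$ it gives

$$\int(\Delta u)^2-c\int|\nabla u|^2=\int\langle H,\widetilde H\rangle\ge\frac1n\int(\Delta u)^2.$$

By essential self-adjointness, the spectrum of −Δ misses the interval (0, nd(d−2)). If 0 lies in the spectrum, it is therefore an eigenvalue. Its eigenfunction is constant, so the volume is finite. Thus infinite volume implies

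$$\lambda_1\ge nd(d-2), \tag{5}$$

which is 8n in case (Q) and 96 in case (O).

## 3. A nonlinear Bochner inequality

Assume that M has infinite volume, and put λ = λ₁(M) > 0. There is a smooth φ > 0 with Δφ = −λφ [Su]. It need not lie in L². Set

$$u=\log\varphi,\qquad m=\nabla u,\qquad H=\nabla^2u,\qquad w=|m|^2.$$

Then Δu = −λ−w and ∇w = 2Hm. The Cheng–Yau estimate [CY] bounds w in terms of λ and the dimension. For a vector field Y, let

$$DY=\varphi^{-2}\operatorname{div}(\varphi^2Y)=\operatorname{div}Y+2\langle m,Y\rangle.$$

**Lemma 3.** There are $\chi_j\in C_c^\infty(M)$ such that $\nu_j=\chi_j^2\varphi^2\,d\mathrm{vol}$ are probability measures and $\int|\nabla\chi_j|^2\varphi^2\to0$. For every smooth Y with |Y| ≤ C(1+|H|),

$$\int DY\,d\nu_j\to0.$$

Moreover, $\liminf\int w^2d\nu_j\ge\lambda^2$.

*Proof.* The first assertion follows from the definition of λ₁ and the identity

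$$\int\big(|\nabla(\chi\varphi)|^2-\lambda\chi^2\varphi^2\big)=\int|\nabla\chi|^2\varphi^2.$$

Integration by parts gives

$$\Big|\int DY\,d\nu_j\Big|\le2\Big(\int|\nabla\chi_j|^2\varphi^2\Big)^{1/2}\Big(\int|Y|^2d\nu_j\Big)^{1/2}.$$

Bochner's formula reads D(Hm) = |H|² + Ric(m,m). Taking Y = Hm therefore shows that $\int|H|^2d\nu_j$ is bounded, and the second assertion follows.

Finally Dm = w−λ, so $\int w\,d\nu_j\to\lambda$. Cauchy–Schwarz gives the last assertion. ∎

Where w > 0, put e = m/√w and

$$a=\langle He,e\rangle,\qquad t=\langle H,P_e\rangle,\qquad b=t-a,$$

$$z=(\mathrm{Id}-P_e)He,\qquad \zeta=\widetilde He-te.$$

Let $\Pi=\widetilde{m\otimes m}=wP_e$. The following vector fields are smooth on all of M:

$$Y_1=w\widetilde Hm,\qquad Y_2=\Pi Hm-\langle\Pi,H\rangle m.$$

**Lemma 4.** Where w > 0,

$$D(wm)=w(w-\lambda+2a),\qquad D(w^2m)=w^2(w-\lambda+4a), \tag{6}$$

$$D(\widetilde Hm)\ge t^2+\varepsilon(t+w+\lambda)^2+2wb+cw+2|\zeta|^2, \tag{7}$$

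$$DY_1=w\big[D(\widetilde Hm)+2at+2\langle z,\zeta\rangle\big], \tag{8}$$

$$DY_2\ge w\Big[b(\lambda-w-3a)+\frac{b^2}k-4kw+3|z|^2-3\langle z,\zeta\rangle\Big]. \tag{9}$$

*Proof.* Formulas (6) and (8) follow from ∇w = 2Hm and

$$\langle Hm,\widetilde Hm\rangle=w(at+\langle z,\zeta\rangle). \tag{10}$$

By (4), $D(\widetilde Hm)=\langle H,\widetilde H\rangle-2wa+cw+2wt$. So (2) gives (7).

For (9), the Ricci identity gives

$$\nabla_V(Hm)=(\nabla_mH)V+R(V,m)m+H^2V.$$

Using (1) and (3), we find

$$\operatorname{div}(\Pi Hm)=wa\,\Delta u+2|Hm|^2-\langle Hm,\widetilde Hm\rangle+\langle\Pi,\nabla_mH\rangle-4kw^2+\langle\Pi,H^2\rangle.$$

On the other hand,

$$\operatorname{div}(\langle\Pi,H\rangle m)=wt\,\Delta u+\langle\Pi,\nabla_mH\rangle+2\langle Hm,\widetilde Hm\rangle.$$

The third derivatives cancel in the difference. Since ⟨Y₂,m⟩ = −w²b, we obtain

$$DY_2=wb(\lambda-w)-4kw^2+2|Hm|^2+\langle\Pi,H^2\rangle-3\langle Hm,\widetilde Hm\rangle.$$

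Complete e to an orthonormal basis e, e₁, …, eₖ of Lₑ. Then

$$\langle P_e,H^2\rangle=|He|^2+\sum_{i=1}^k|He_i|^2\ge|He|^2+\frac{b^2}{k},\qquad |He|^2\ge a^2+|z|^2.$$

Together with (10), these give (9). ∎

For constants α, β, ρ and γ ∈ [1/2, 7/3], put

$$Y=Y_1+\gamma Y_2+(1-\alpha)w^2m+(\alpha-\beta)\lambda wm.$$

In the resulting lower bound for DY/w, the terms involving z and ζ are

$$2|\zeta|^2+(2-3\gamma)\langle z,\zeta\rangle+3\gamma|z|^2.$$

This is nonnegative, since (2−3γ)² ≤ 24γ. Now write

$$w=\lambda(1+W),\qquad a=\lambda A,\qquad b=\lambda B,\qquad v=1+W+A+B.$$

Combining (6)–(9) gives

$$DY\ge\lambda^2w\,q(W,A,B)+(c-4k\gamma-\rho\lambda)w^2, \tag{11}$$

where

$$\begin{aligned}q={}&v^2+\varepsilon(v+1)^2+2Av+(\rho-1)(1+W)+\gamma\Big(\frac{B^2}k-B(W+3A)\Big)\\&-\alpha(W^2+4WA+2A)-\beta(W+2A).\end{aligned}$$

Where w = 0 we have DY = 0, and we read the right side of (11) as zero. Integrating (11) with Lemma 3 proves the following.

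**Proposition 5.** If ρ > 0 and q ≥ 0 on ℝ³, then λ₁ ≥ (c−4kγ)/ρ.

## 4. The explicit bounds

### Choice of constants

Put G = 1+ε+γ/k, and define the column vectors

$$\mathbf y=(W,A,1)^T,\qquad \mathbf p=\big(1+\varepsilon-\tfrac\gamma2,\ 2+\varepsilon-\tfrac{3\gamma}2,\ 1+2\varepsilon\big)^T.$$

Completing the square in B gives

$$q=G\big(B+\mathbf p^T\mathbf y/G\big)^2+\mathbf y^T\mathbf S\,\mathbf y,$$

where **S** is the symmetric matrix

$$\mathbf S=\begin{pmatrix}1+\varepsilon-\alpha&2+\varepsilon-2\alpha&\frac12(1+4\varepsilon+\rho-\beta)\\ *&3+\varepsilon&2+2\varepsilon-\alpha-\beta\\ *&*&4\varepsilon+\rho\end{pmatrix}-\frac{\mathbf p\,\mathbf p^T}G.$$

In the table, k = 7 in the first row and k = 3 in the others. The integer ℓ clears denominators.

| Row | ε | γ | ρ | α | β | ℓ | ℓ(S₁₁, S₁₂, S₂₂) | ℓ(S₁₃, S₂₃, S₃₃) |
|---|---|---|---|---|---|---|---|---|
| (O) | 1 | 1 | 1/5 | 9/10 | 1 | 20 | (1, 3, 59) | (0, 0, 0) |
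| n=3 | 1/2 | 1/2 | 2/5 | 1/2 | 2/5 | 80 | (5, 15, 133) | (0, 0, 0) |
| n=4 | 1/3 | 1 | 1/3 | 5/6 | 1 | 12 | (1, 3, 35) | (0, 0, 0) |
| n=5 | 1/4 | 3/2 | 2/7 | 15/14 | 10/7 | 28 | (1, 3, 91) | (0, 0, 0) |
| n=6 | 1/5 | 2 | 16/63 | 7/6 | 221/126 | 252 | (3, −12, 720) | (0, 20, 1) |
| n=7 | 1/6 | 7/3 | 109/420 | 23/20 | 39/20 | 420 | (7, −56, 946) | (−5, 62, 5) |
| ∞ | 0 | 7/3 | 4/7 | 31/32 | 99/56 | 448 | (7, −35, 777) | (−2, 48, 4) |

In the first four rows, the upper 2×2 block is positive definite and all other entries vanish. In the last three rows, the leading principal minors of ℓ**S** are

$$(3,\,2016,\,816),\qquad(7,\,3486,\,1592),\qquad(7,\,4214,\,4340).$$

So q ≥ 0 in every row. Proposition 5 gives **λ₁ ≥ 100 in case (O)**, and λ₁ ≥ 25, 36, 49, 63 in case (Q) for n = 3, 4, 5, 6.

Now let n ≥ 7. For fixed γ and k, the polynomial q is affine in (ε, ρ, α, β). Take the convex combination of the last two rows with weights 6ε and 1−6ε, where ε = 1/(n−1). Then q ≥ 0 and ρ = 4/7−131ε/70 > 0. Moreover

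$$(c-12\gamma)-\rho(14n-21)=\frac{22-131\varepsilon}{10}>0.$$

Hence λ₁ ≥ 14n−21. The case n = 2 is (5). This proves the lower bounds in Theorem B.

### Sharpness

The symmetric space Xₙ = SO₀(4,n)/(SO(4)×SO(n)) is quaternionic Kähler. Let Γ be a torsion-free cocompact lattice in SO₀(4,n−1), and put M = Γ\Xₙ. The normal exponential map identifies M with the rank-four normal bundle of the compact totally geodesic submanifold Z = Γ\Xₙ₋₁.

Identify a tangent space with ℝ⁴⊗ℝⁿ. A unit normal to Z has the form f⊗eₙ. Its Jacobi operator has a single nonzero eigenvalue, with eigenspace

$$(f^\perp\otimes e_n)\oplus(f\otimes e_n^\perp).$$

This space has dimension n+2, so the eigenvalue is −4. Its first summand is normal to Z and its second is tangent to Z. The volume density at distance r from Z is therefore proportional to

$$\sinh^3(2r)\cosh^{n-1}(2r).$$

In particular, M has infinite volume. The test functions $e^{-sr}$ with s > n+2 give λ₁ ≤ (n+2)². Thus equality holds in Theorem B for n ≤ 5, and λ₁ ≤ 64 for n = 6.

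For n ≥ 7, the function $\cosh^{2-n}(2r)$ lies in L². Direct differentiation shows that it is an eigenfunction with eigenvalue 16(n−2). This completes the proof of Theorem B. ∎

## 5. Uniform strictness in rank one

Let X be the Cayley hyperbolic plane and x = 10, or let X be quaternionic hyperbolic n-space with 2 ≤ n ≤ 5 and x = n+2. The volume entropy of X is $\delta_X=dn+d-2$. In all five cases $2x<\delta_X$.

**Proposition 6.** The infimum of λ₁(Γ\X), over discrete groups Γ of infinite covolume, is strictly greater than x².

This proves Theorem A(1). We first rule out the limiting configuration.

**Lemma 7.** There is no smooth function f on X such that e = ∇f is a unit vector field, Δf = −2x, and ⟨∇²f,Pₑ⟩ = −2k.

*Proof.* Suppose that f exists. Its gradient lines are complete geodesics. Let ξ₊(p) and ξ₋(p) be the forward and backward endpoints of the line through p.

Put U = −∇²f and U₀ = Id+Pₑ−2e⊗e. The Busemann functions h₊ and h₋ centred at ξ₊(p) and ξ₋(p), normalized to vanish at p, both have Hessian U₀ at p. Since f is 1-Lipschitz,

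$$-h_+\le f-f(p)\le h_-.$$

Hence −U₀ ≤ U ≤ U₀.

Bochner's formula gives |U|² = −Ric(e,e) = |U₀|². So the nonnegative operators U₀−U and U₀+U have zero inner product, and therefore zero product. It follows that

$$e^\perp=E_+\oplus E_-,\qquad E_\pm=e^\perp\cap\ker(U_0\mp U).$$

The two ranks are upper semicontinuous with constant sum, so they are constant. Since $\operatorname{tr}U=2x<\delta_X=\operatorname{tr}U_0$, we have E₋ ≠ 0. Since ⟨U₀−U,Pₑ⟩ = 0, we have $L_e\cap e^\perp\subset E_+$.

Fix a level set Σ of f and a point p ∈ Σ. A vector V tangent to Σ determines a Jacobi field with initial data (V, −UV). This field is stable exactly when V ∈ E₊, and unstable exactly when V ∈ E₋. Thus $\ker d(\xi_\pm|_\Sigma)=E_\pm$.

By the constant rank theorem, Σ has local product coordinates p(s,s′), with p(0,0) = p, in which ξ₊ depends injectively on s alone and ξ₋ depends on s′ alone.

Let $\mathcal H_s$ be the horosphere through p(s,s′) centred at ξ₊(s). It is independent of s′, because its Busemann function has gradient normal to Σ along the leaf s = const. Similarly, the horosphere $\mathcal K_{s'}$ through p(s,s′) centred at ξ₋(s′) is independent of s. Thus *every $\mathcal H_s$ is tangent to every $\mathcal K_{s'}$.*

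Let N be the nilpotent Iwasawa group fixing ξ₊(0), and let $g_\tau$ be a nontrivial one-parameter subgroup of its centre. Along the leaf s = 0, its Killing field lies in $L_e\cap e^\perp\subset E_+$, so it is tangent to that leaf. Hence, for small τ, the horosphere $g_\tau\mathcal K_0$ is one of the $\mathcal K_{s'}$.

Fix a small s ≠ 0, which is possible because E₋ ≠ 0. Then $g_\tau\mathcal K_0$ is tangent to $\mathcal H_s$ for all small τ. The signed distance between horospheres with distinct centres is real analytic. These two centres coincide for at most one value of τ, and that value is nonzero. So the tangency persists for τ in a half-line.

However, project X along geodesics from ξ₊(0) onto ∂X∖{ξ₊(0)} ≅ N. Both $\mathcal K_0$ and $\mathcal H_s$ have relatively compact image, and $g_\tau$ acts properly on N. Therefore $g_\tau\mathcal K_0$ and $\mathcal H_s$ are disjoint for large |τ|. This is a contradiction. ∎

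*Proof of Proposition 6.* Suppose that groups Γᵢ of infinite covolume satisfy λ₁(Γᵢ\X) → x². Choose φᵢ as in §3. Harnack's inequality and interior estimates on X bound all derivatives of log φᵢ of positive order, uniformly in i. Using the quantities attached to φᵢ, put

$$\Psi_i=w\big[(w-x^2)^2+(b+2kx)^2\big],$$

extended by zero where w = 0.

By Lemma 3, choose probability measures $\nu_i=\chi_i^2\varphi_i^2\,d\mathrm{vol}$ with $\int|\nabla\chi_i|^2\varphi_i^2\to0$. Then $\int DY\,d\nu_i\to0$ for each of our vector fields, because they are uniformly bounded. We claim that

$$\int\Psi_i\,d\nu_i\to0. \tag{12}$$

In the first four rows of the table, q is a positive definite quadratic form in (W, A, B+2k/x), and c−4kγ = ρx². In these cases (12) follows from (11).

There remains case (Q) with n = 2. Put θ = t+w+λ/2. By (6) and (7),

$$D\big(\widetilde Hm+(w+\lambda/2)m\big)\ge2\theta^2+2|\zeta|^2-\tfrac12(\lambda-16)w.$$

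So θ and ζ tend to zero in L²(νᵢ). Substituting B = −3/2−W−A+θ/λ into (9), and using (6), gives

$$D(Y_2-w^2m-12wm)\ge\lambda^2w\big[\tfrac13(W+A)^2+3A^2\big]-C\big(|\theta|+|\zeta|+|\lambda-16|\big).$$

This proves (12) in this case too.

Let $\overline\Psi_i(p)$ be the mean of Ψᵢ over the unit ball about p in X. For d(p,p′) ≤ 1 we have φᵢ(p) ≤ Cφᵢ(p′), and

$$\chi_i(p)^2\le2\chi_i(p')^2+2\int_{[p,p']}|\nabla\chi_i|^2.$$

Integrate over such pairs modulo Γᵢ. The boundedness of Ψᵢ and the invariance of Liouville measure under the geodesic flow give

$$\int\overline\Psi_i\,d\nu_i\le C\int\Psi_i\,d\nu_i+C\int|\nabla\chi_i|^2\varphi_i^2\longrightarrow0.$$

Choose points pᵢ with $\overline\Psi_i(p_i)\to0$. Move pᵢ to a fixed point by an isometry, and normalize φᵢ to equal 1 there. A subsequence converges locally smoothly to a positive solution of Δφ = −x²φ on X, for which Ψ = 0 on a ball.

This solution is not constant on the ball. So w = x² and b = −2kx on an open set, and hence everywhere by analyticity. The function f = (log φ)/x then contradicts Lemma 7. ∎

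## 6. Critical exponents and topology at infinity

### Proof of Theorem C

We recall the standard link between λ₁ and δ [Su, C1]. Let X be any quaternionic or Cayley hyperbolic space, let M = Γ\X, and fix o ∈ X. Suppose that

$$\sigma>\delta_X/2,\qquad \mu:=\sigma(\delta_X-\sigma)<\lambda_1(M).$$

The Green function of −Δ−μ on X is bounded below by a positive multiple of $e^{-\sigma r}$. Take a nonnegative $\chi\in C_c^\infty(M)$ that is positive at the image of o. Unfolding the resolvent gives

$$\sum_{g\in\Gamma}e^{-\sigma d(\cdot,go)}\le C(-\Delta-\mu)^{-1}\chi\in L^2(M). \tag{13}$$

In particular,

$$\delta(\Gamma)\le\frac{\delta_X}2+\sqrt{\frac{\delta_X^2}4-\lambda_1(M)}.$$

Theorem C now follows from §4 and Proposition 6. ∎

### Proof of Theorem A(2)

**Step 1: the function F.** Take σ = 63/4. Then σ < 16 and σ(22−σ) < 100 ≤ λ₁. Corlette's bound would not allow such a choice. By (13),

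$$F(p)=\sum_{g\in\Gamma}\cosh^{-\sigma}d(p,go)$$

belongs to L²(M). Each derivative of $\cosh^{-\sigma}r$ is bounded by a constant times $\cosh^{-\sigma}r$. So F is smooth, and f = log F has bounded derivatives of every positive order.

Put $\psi=\cosh^{-\sigma}r$ and T = tanh r. The eigenvalues of −∇²ψ/(σψ), in increasing order, are

$$1-(1+\sigma)T^2\ \ (\text{once}),\qquad 1\ \ (8\text{ times}),\qquad 1+T^2\ \ (7\text{ times}).$$

Its trace on any 13-plane is therefore at least 13+(3−σ)T² ≥ 16−σ.

Sum over Γ and use ∇²f ≤ ∇²F/F. The trace of ∇²f on every 13-plane is then at most −σ(16−σ). Consequently,

$$\nabla^2f\ \text{ has everywhere at least four eigenvalues }\le-\sigma(16-\sigma)/13. \tag{14}$$

**Step 2: a uniformly Morse perturbation.** Since f need not be proper, we lift it to X. We claim that for every η > 0 there is a smooth function $\hat f$ on X with

$$\|\hat f-f\|_{C^3}<\eta,\qquad \inf_X\big(|\nabla\hat f|+|\det\nabla^2\hat f|\big)>0. \tag{15}$$

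We do not require $\hat f$ to be Γ-invariant.

Cover X by closed unit balls, divided into finitely many families so that within each family the doubled balls are disjoint. Identify each doubled ball with a fixed one by an isometry. Modulo constants, the restrictions of f form a precompact set in C².

By Sard's theorem, each member of its closure becomes Morse on the closed unit ball after adding a fixed cutoff times an arbitrarily small linear function of normal coordinates. The same perturbation gives a positive lower bound for the expression in (15) on that ball, uniformly over a C² neighbourhood of that member.

By compactness, finitely many such perturbations give a uniform bound on all balls of the first family. Treat the remaining families in turn, using perturbations small enough to keep half of each earlier bound. This proves the claim.

**Step 3: deformation.** Let

$$\omega:(D^j,\partial D^j)\to(M,\{F<s\}),\qquad j\le3,$$

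be continuous, and lift it to X. Choose η so small that f∘ω < log s−3η on ∂Dʲ. By (14), we may also arrange that $\nabla^2\hat f$ has at least four negative eigenvalues everywhere.

The downward gradient flow of $\hat f$ is complete. If $\hat f$ is bounded below along a trajectory, then $|\nabla\hat f|\to0$ along it, because the Hessian is bounded. By (15) and the inverse function theorem, the critical points are uniformly separated, and every point with sufficiently small gradient is close to one of them. Such a trajectory therefore converges to a critical point.

The countably many stable manifolds have codimension at least four. After an arbitrarily small perturbation, ω misses all of them. Then $\hat f\to-\infty$ along every trajectory starting in ω(Dʲ).

By compactness and monotonicity, the flow carries ω(Dʲ) in finite time into

$$\{\hat f<\log s-\eta\}\subset\{F<s\}.$$

The boundary stays in this set throughout. Projecting the homotopy to M shows that (M, {F < s}) is 3-connected. ∎

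### Proof of Theorem A(3)

If the injectivity radius is bounded below, unit balls in M have volume bounded below. Since F ∈ L² and |∇ log F| ≤ σ, the function F tends to zero at infinity. Thus −f is proper and bounded below.

By (14), a C²-close Morse approximation of −f has only critical points of index at most 12. Morse theory gives the required CW complex. ∎
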